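\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}

\title{A General Characterization of Truthful Voting with Lotteries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the truthful voting rules that map von Neumann--Morgenstern utilities to lotteries, for any number of voters and alternatives, without assuming finite message spaces, unanimity, or smoothness. Outside a null set of profiles, every such rule is uniquely the sum of one term for each voter and a signed superposition of yes/no votes between two lotteries. With three alternatives the signs can be removed, so Gibbard's decomposition into unilateral and duple rules extends to cardinal utilities. With four or more it fails: we construct a truthful rule which is neither a mixture of such rules nor a limit of mixtures. We then use the characterization to find the best welfare guarantee of any truthful rule with $m$ alternatives and at least $m$ voters. It is $\Theta(m^{-2/3})$ for unit-range utilities and $\Theta((m\log m)^{-1/2})$ for unit-sum utilities.
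\end{abstract}

\section{Introduction}

A group must choose one of $m$ alternatives. It cannot use money, but it may use chance. Which procedures make honesty a dominant strategy? For deterministic procedures the answer is the theorem of Gibbard~\cite{G73} and Satterthwaite~\cite{S75}. For randomized procedures that ask only for rankings, Gibbard~\cite{G77} showed that every truthful rule is a mixture of \emph{unilateral} rules, which listen to one voter, and \emph{duple} rules, which hold a vote between two options.

A voter who compares lotteries has a utility function, however, and by the revelation principle the general dominant-strategy mechanism is one that asks for it. Such cardinal rules have been characterized under extra hypotheses: finitely many messages~\cite{G78}, unanimity~\cite{H80}, or two continuous derivatives~\cite{BBS98}. Barber\`a, Bogomolnaia, and van der Stel~\cite{BBS98} exhibit a large class of truthful rules, namely all mixtures of unilateral rules and votes between two lotteries. To our knowledge it has remained open whether there are others, and no general characterization has been available.

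For one agent the matter is settled by convex analysis. Frongillo and Kash~\cite{FK} show that truthful mechanisms, scoring rules, and responsive lotteries are all given by subgradients of convex functions. They treat several agents by applying this result to each agent separately, and remark that a finer treatment is desirable. The difficulty is that a single lottery must be a subgradient of $n$ different convex functions at once, and the single-agent theorem does not say when this can happen.

In this paper we solve that compatibility problem for voting. Let $a$ be a direction in which a lottery can be moved. A voter with utility vector $u_i$ favors the move when $a\cdot u_i>0$. We show that voters can interact only through these yes/no opinions. Informally, every truthful rule has the form
\begin{equation}\label{eq:informal}
f(u_1,\dots,u_n)=p_0+\sum_{i=1}^n\nabla G_i(u_i)+\int a\;w\bigl(a;\,\sgn(a\cdot u_1),\dots,\sgn(a\cdot u_n)\bigr)\,da ,
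\end{equation}
where the $G_i$ are convex and $w$ is a signed, generalized weight.

\subsection{Our Contribution}

Our main result (Theorem~\ref{thm:main}) makes~\eqref{eq:informal} precise. It shows that this form, together with convexity of each voter's indirect utility, is necessary and sufficient for truthfulness up to a null set, and that the ingredients are unique. A rule is a priori a function of $n$ points on a sphere. The theorem reduces it to one object on a single sphere for each coalition.

\subsubsection{Mixtures}

If $w$ is increasing in each vote, then~\eqref{eq:informal} is a mixture of unilateral and duple rules. We show that this can always be arranged for three alternatives (Theorem~\ref{thm:three}). For four or more alternatives it cannot, even with two voters and even in the limit (Theorem~\ref{thm:four}). Thus the natural cardinal version of Gibbard's theorem holds exactly up to three alternatives, and the signed weights in our characterization are needed.

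\subsubsection{Limits of Truthful Voting}

Although new rules exist, they are severely constrained. Let $g(z)$ be the lottery chosen when everyone reports $z$. We show that every anonymous truthful rule satisfies, coordinatewise and almost everywhere,
\[
f(u_1,\dots,u_n)\le\frac1n\sum_{i=1}^n\bigl(g(u_i)+g(-u_i)\bigr),
\]
with a similar bound in the absence of anonymity (Theorem~\ref{thm:dom}). This turns impossibility questions about $n$ voters into questions about one convex function. We obtain a stable form of the random dictatorship theorem (Corollary~\ref{cor:rd}), and tight welfare bounds under both standard normalizations of utility (Theorem~\ref{thm:welfare}). In both cases, cardinal reports improve on rankings by at most a constant factor.

\subsubsection{Summary of Novel Results}

\begin{enumerate}
\item A characterization, up to null sets, of all truthful cardinal voting rules;
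\item All of them are mixtures of unilateral and duple rules when $m=3$, but not when $m\ge4$;
\item Every truthful rule is at most twice a lottery that is additive across voters;
\item Anonymous truthful rules that are nearly unanimous are close to random dictatorship, uniformly in $m$ and $n$;
\item The optimal order of the truthful welfare ratio for unit-range and unit-sum utilities.
\end{enumerate}

\subsection{Related Work}

The closest work is that of Barber\`a et al.~\cite{BBS98}. We take from them the notion of a duple between two lotteries and the idea of integrating over a continuum of duples. They also use differential consequences of truthfulness, to prove that twice continuously differentiable truthful rules are mixtures of unilateral ones. Gibbard~\cite{G78} decomposes dominant-strategy game forms with finitely many strategies into unilateral and duple game forms. Hylland~\cite{H80} shows that unanimity forces random dictatorship; see also~\cite{DPS07,N13}. The single-voter case is the theory of responsive lotteries~\cite{FT10,FK}.

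For unit-range utilities, Filos-Ratsikas and Miltersen~\cite{FM14} prove that truthful \emph{ordinal} rules have welfare ratio $O(m^{-2/3})$, and Lee~\cite{L19} gives a rule attaining this order. The former paper also shows that cardinal rules strictly outperform ordinal ones when $m=3$, so the restriction matters. For unit-sum utilities, the harmonic rule of Boutilier et al.~\cite{B15} has ratio $\Omega((m\log m)^{-1/2})$. Bhaskar, Dani, and Ghosh~\cite{BDG18} show that it is truthful and of optimal order among truthful ordinal rules. For cardinal rules, Bhaskar and Ghosh~\cite{BG18} prove the weaker bound $O(m^{-1/2})$. Our hard profiles are modeled on those used for ordinal rules; the new step is showing that they defeat every truthful rule.

With money, the corresponding deterministic characterization is Roberts' theorem~\cite{R79}. Tight bounds for multi-agent truthfulness in expectation were recently obtained for scheduling~\cite{ACKKS26,Li26,WXZ26}, a setting with payments and private allocations. We do not use these results.

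Our tools also have precedents. Orthogonal expansions were brought to social choice by Kalai~\cite{K02}. Weil~\cite{W76} showed that every centrally symmetric convex body is a generalized signed sum of segments. The change we find between $m=3$ and $m=4$ parallels the classical fact that such a sum can always be taken positive in the plane, but not in higher dimensions~\cite{Sch14}.

\subsection{Notation}

There are $n$ voters and $m\ge3$ alternatives, and $\Delta\subset\R^m$ is the set of lotteries. Adding a constant to a utility vector does not change preferences, so we work in $\V=\{z\in\R^m:\sum_jz_j=0\}$ with type space $\T=\V\setminus\{0\}$. When we call a lottery $p$ a subgradient, we mean its projection $p-\ones/m\in\V$. We write $\ones_B$ for the indicator vector of a set $B$ of alternatives, and $z^j$ for the projection of $\ones_{\{j\}}$ to $\V$.

The unit sphere of $\V$ is $\Sp$, with surface measure $da$, and $\Hh_\ell$ is the space of spherical harmonics of degree $\ell$. We let $\xi=(\xi_1,\dots,\xi_n)$ be a standard Gaussian vector in $\V^n$, and $L^2$ refers to its law. ``Almost every'' (a.e.) refers to Lebesgue measure, and $\sgn(0)=0$. The standard facts we need are stated in Appendix~\ref{sec:primer}.

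\section{Truthful Voting Rules}

\begin{definition}
A \emph{rule} is a function $f:\T^n\to\Delta$. It is \emph{truthful} if $u_i\cdot f(u)\ge u_i\cdot f(u_i',u_{-i})$ for all $i$, $u\in\T^n$, and $u_i'\in\T$. It is \emph{anonymous} if it is invariant under permutations of the voters.
\end{definition}

We start from the single-agent characterization~\cite[Theorem 1]{FK}. In our setting it also shows that no measurability assumption is needed.

\begin{lemma}\label{lem:single}
Let $f$ be truthful and $h_i(u)=u_i\cdot f(u)$. Then $h_i(\cdot,u_{-i})$ is the support function of a subset of $\Delta$, and $f(u)$ is a subgradient of it at $u_i$. Moreover, $f$ is Lebesgue measurable, and for each $\lambda>0$ we have $f(\lambda u_i,u_{-i})=f(u)$ for a.e.\ $u$.
\end{lemma}

\begin{proof}
Truthfulness says that $h_i(u)=\sup_z u_i\cdot f(z,u_{-i})$, with the supremum attained at $z=u_i$. This gives the first claim.

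For measurability we use induction on $n$, the case $n=0$ being trivial. For fixed $u_1$, the rule $f(u_1,\cdot)$ is truthful and hence measurable. So $h_1$ is measurable in $u_{-1}$ and continuous in $u_1$, and thus jointly measurable. The set where its partial derivatives in $u_1$ exist is measurable, and it has full measure by Fact~\ref{fact:convex} and Fubini's theorem. On this set $f=\ones/m+\nabla_{u_1}h_1$, so $f$ is measurable.

The last claim holds because the gradient of a support function is constant along rays.
\end{proof}

Next we define the votes. For a nonempty coalition $S$ and a finite signed measure $\mu$ on $\Sp$, let
\begin{equation}\label{eq:vote}
B_S[\mu](u)=\int_\Sp a\prod_{i\in S}\sgn(a\cdot u_i)\,\mu(da).
\end{equation}
We identify a density $\rho$ with the measure $\rho(a)\,da$. Every function of $n$ signs is a linear combination of products of signs, so the integral in~\eqref{eq:informal} is a constant plus a sum of such terms. We will allow $\mu$ to be more general than a measure.

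\begin{definition}
A \emph{weight} is a linear functional $\mu$ on the polynomial functions on $\Sp$. Its \emph{components} are the harmonics $Y_\ell\in\Hh_\ell$ satisfying $\mu(Q)=\int QY_\ell\,da$ for all $Q\in\Hh_\ell$. It is an \emph{$S$-weight} if $Y_\ell=0$ unless $\ell\equiv|S|+1\pmod 2$. We set $B_S[\mu]=\sum_\ell B_S[Y_\ell]$ whenever this series converges in $L^2$.
\end{definition}

The parity condition only discards components for which~\eqref{eq:vote} vanishes by symmetry.

We will recognize votes by their Hermite coefficients. For a function $\phi\in L^2$ with values in $\V$, let $\widehat\phi(x)=\E\,\phi(x+\xi)$. For $k\in\mathbb{Z}_{\ge0}^n$ with $|k|=\sum_ik_i$, define the tensor
\[
D_k(\phi)=\nabla_{x_1}^{k_1}\cdots\nabla_{x_n}^{k_n}\widehat\phi(0)\in\V^{\otimes(|k|+1)}.
\]
It has one index for each derivative and one for the value of $\phi$. By Fact~\ref{fact:hermite}, these tensors determine $\phi$ and depend continuously on it.

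Let $\theta(t)=\E\sgn(t+Z)$ for a standard normal $Z$, and let $s_r=\theta^{(r)}(0)$. Since $\theta$ is odd and $t\theta'+\theta''=0$, we have
\begin{equation}\label{eq:s}
s_0=0,\qquad s_1=\sqrt{2/\pi},\qquad s_{r+2}=-r\,s_r .
\end{equation}
So $s_r\ne0$ exactly when $r$ is odd. For $k$ with support $S$, put $s(k)=\prod_{i\in S}s_{k_i}$. We say that $\phi$ \emph{matches} $(S,\mu)$ if
\begin{equation}\label{eq:match}
D_k(\phi)=
\begin{cases}
s(k)\,\mu\bigl(a^{\otimes(|k|+1)}\bigr)&\text{if $k$ has support $S$,}\\
0&\text{otherwise,}
\end{cases}
\end{equation}
where $\mu$ is applied to each entry of the tensor.

\begin{lemma}\label{lem:match}
If $\mu$ is a finite signed measure, then the integral~\eqref{eq:vote} matches $(S,\mu)$. For any weight $\mu$, a function $\phi\in L^2$ matches $(S,\mu)$ if and only if $\sum_\ell B_S[Y_\ell]$ converges to $\phi$. In particular, the two definitions of $B_S[\mu]$ agree for measures.
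\end{lemma}

\begin{proof}
The Gaussian smoothing of~\eqref{eq:vote} is $\int a\prod_{i\in S}\theta(a\cdot x_i)\,\mu(da)$. Differentiating at $0$ gives the first claim. If the series converges, its sum matches $(S,\mu)$, because $D_k$ is continuous and $\mu(Q)=\sum_\ell\int QY_\ell\,da$ for every polynomial $Q$.

Conversely, let $\phi$ match $(S,\mu)$. The orthogonal group $O(\V)$ acts on functions and on weights by
\[
(R\phi)(u)=R\,\phi(R^{-1}u_1,\dots,R^{-1}u_n),\qquad (R\mu)(Q)=\mu(Q\circ R).
\]
Then $R\phi$ matches $(S,R\mu)$. Applying the averaging operator $\Pi_\ell$ of Fact~\ref{fact:harm}, we find that $\Pi_\ell\phi$ matches $(S,Y_\ell)$, so $\Pi_\ell\phi=B_S[Y_\ell]$. The $\Pi_\ell$ are mutually orthogonal projections, so the series converges. Its sum has the same tensors as $\phi$ and therefore equals $\phi$.
\end{proof}

We can now give the characterization. The idea is that truthfulness makes every tensor $D_k$ fully symmetric, while the absence of money gives each voter a recursion for its trace. By symmetry all voters' recursions concern the same trace, and the votes are their only common solutions.

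\begin{theorem}\label{thm:main}
A measurable rule $f$ agrees a.e.\ with a truthful rule if and only if both of the following hold.
\begin{enumerate}
\item There are a lottery $p_0$, convex positively homogeneous functions $G_i:\V\to\R$ with $\E\nabla G_i(\xi_i)=0$, and an $S$-weight $\mu_S$ for each coalition with $|S|\ge2$, such that for a.e.\ $u$,
\begin{equation}\label{eq:main}
f(u)=p_0+\sum_{i=1}^n\nabla G_i(u_i)+\sum_{|S|\ge2}B_S[\mu_S](u).
\end{equation}
\item For each $i$ and a.e.\ $u_{-i}$, the function $u_i\mapsto u_i\cdot f(u)$ agrees a.e.\ with a convex function.
\end{enumerate}
Moreover, $p_0$, the $G_i$, and the $\mu_S$ are uniquely determined by $f$.
\end{theorem}

\begin{proof}
Let $f$ be truthful. Condition (2) holds by Lemma~\ref{lem:single}. Put $\phi=f-\ones/m$ and $D_k=D_k(\phi)$. Write $\phi=\sum_S\phi_S$, where $\phi_S$ is the part of the Hermite expansion involving exactly the voters in $S$. Thus $D_k(\phi_S)$ equals $D_k$ if $k$ has support $S$, and is zero otherwise.

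Let $p_0=\E f(\xi)$ and $G_i(z)=\E h_i(z,\xi_{-i})-z\cdot p_0$. By Lemma~\ref{lem:single}, $G_i$ is convex and positively homogeneous, and $\nabla G_i(z)=\E f(z,\xi_{-i})-p_0=\phi_{\{i\}}(z)$ a.e. It remains to identify $\phi_S$ for $|S|\ge2$. Fix such an $S$.

\paragraph{1. Each $D_k$ is a symmetric tensor.}
The function $h_i$ is Lipschitz in $u_i$ with gradient $\phi$ a.e. Hence $\widehat\phi(x)=\nabla_{x_i}\E h_i(x+\xi)$, and the Jacobian of $\widehat\phi$ in $x_i$ is symmetric. This holds for every $i$. So $D_k$ is unchanged when its value index is exchanged with any derivative index, and these exchanges generate all permutations. We may therefore write $\tr$ for contraction of two indices without saying which two.

\paragraph{2. Each voter gives a trace recursion.}
By Lemma~\ref{lem:single}, for all $\lambda>0$,
\[
\widehat\phi(x)=\E\,\phi(\lambda x_i+\lambda\xi_i,\;x_{-i}+\xi_{-i}).
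\]
The derivative in $\lambda$ of the Gaussian density with covariance $\lambda^2I$ is $\lambda$ times its Laplacian. Differentiating at $\lambda=1$ thus gives
\[
(x_i\cdot\nabla_{x_i})\widehat\phi+(\nabla_{x_i}\cdot\nabla_{x_i})\widehat\phi=0 .
\]
Now take derivatives of order $k$ at $x=0$. With $e_i$ the $i$th unit multi-index, we get
\begin{equation}\label{eq:rec}
\tr D_{k+2e_i}=-k_i\,D_k\qquad\text{for all $k$ and $i$.}
\end{equation}

\paragraph{3. Even orders vanish.}
Let $k$ have support $S$, and suppose $k_i=2r$ for some $i\in S$. Choose $j\in S\setminus\{i\}$. We compute $\tr^rD_{k+2re_j}$ twice, using~\eqref{eq:rec} $r$ times for voter $j$ and then $r$ times for voter $i$. This gives
\[
k_j(k_j+2)\cdots(k_j+2r-2)\,D_k=(2r-2)(2r-4)\cdots0\cdot D_{k+2re_j-2re_i}=0 .
\]
As $k_j\ge1$, we conclude that $D_k=0$.

\paragraph{4. Odd orders come from a single weight.}
For $k$ with support $S$ and $k_i$ odd for all $i\in S$, let $M_k=D_k/s(k)$. By~\eqref{eq:s} and~\eqref{eq:rec}, $M_k=\tr M_{k+2e_i}$ for each $i\in S$. Suppose $k$ and $k'$ are two such indices with $|k|=|k'|$, and let $k''$ be their coordinatewise maximum. Then $M_k$ and $M_{k'}$ are the same iterated trace of $M_{k''}$, so they are equal.

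We thus have one symmetric tensor $M^{(r)}$ of each order $r=|S|+1,|S|+3,\dots$, and $M^{(r)}=\tr M^{(r+2)}$. Define $\mu_S$ on homogeneous polynomials of these degrees by $\mu_S(a^{\otimes r})=M^{(r)}$. The trace identity says that $\mu_S(\|a\|^2Q)=\mu_S(Q)$. Every polynomial function on $\Sp$ with the parity of $|S|+1$ is the restriction of such a homogeneous polynomial, which is unique up to powers of $\|a\|^2$. So $\mu_S$ is well defined on these functions. Setting it to zero on the opposite parity gives an $S$-weight.

By Step 3 and the construction, $\phi_S$ matches $(S,\mu_S)$. Lemma~\ref{lem:match} now gives $\phi_S=B_S[\mu_S]$, which proves~\eqref{eq:main}.

\paragraph{5. Uniqueness.}
In any representation~\eqref{eq:main}, the term indexed by a coalition has nonzero tensors only at indices with that support. So the terms are determined by $f$. The gradient determines $G_i$ because $G_i(0)=0$, and~\eqref{eq:match} determines $\mu_S$.

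\paragraph{6. Sufficiency.}
Assume (1) and (2), and fix $i$. The identity $\nabla_{u_i}(u_i\cdot\psi)=\psi$ holds in the sense of distributions for each of the following $\V$-valued functions $\psi$: those not depending on $u_i$; the function $\nabla G_i(u_i)$, by Euler's identity; and $B_S[Y_\ell]$ for $i\in S$, since $\nabla_{u_i}|a\cdot u_i|=a\sgn(a\cdot u_i)$. It is preserved by sums and $L^2$ limits, so it holds for $f-\ones/m$. Using a countable dense set of test functions, it then holds in the variable $u_i$ for a.e.\ fixed $u_{-i}$.

Thus $f$ is a.e.\ the gradient of the convex function in (2). The subgradient inequality gives, for a.e.\ $(u,u_i')$,
\[
u_i\cdot f(u)\ge u_i'\cdot f(u_i',u_{-i})+(u_i-u_i')\cdot f(u_i',u_{-i})=u_i\cdot f(u_i',u_{-i}).
\]
To remove the exceptional set, let $f_N(u)=\E f(u+\xi/N)$. Apply the last inequality to $u+\xi/N$ and an independent perturbation of $u_i'$, and take expectations. This gives $u_i\cdot f_N(u)\ge u_i\cdot f_N(u_i',u_{-i})-O(1/N)$ for all $u$ and $u_i'$. By Tychonoff's theorem, $(f_N)$ has a cluster point in the topology of pointwise convergence, and this cluster point is a truthful rule. It equals $f$ wherever $f_N\to f$, which is almost everywhere.
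\end{proof}

\subsection{Polynomial Weights}

Call a rule \emph{regular} if it equals $p_0+\sum_i\phi_i(u_i)+\sum_{|S|\ge2}B_S[\rho_S](u)$ at every profile, where the $\phi_i:\T\to\V$ are continuous with Gaussian mean zero and the $\rho_S$ are polynomial densities. Regular rules are continuous, by dominated convergence. They approximate every truthful rule, and do so even on the null set of unanimous profiles.

For a rule $f$, its \emph{diagonal} is $g(z)=f(z,\dots,z)$. If $f$ is truthful, then changing one report from $u_i$ to $z$ cannot lower $z\cdot f$. It also cannot raise $u_i\cdot f$, so it raises $z\cdot f$ by at most $\sqrt2\,\|u_i-z\|$. Hence
\begin{equation}\label{eq:diag}
0\le z\cdot g(z)-z\cdot f(u)\le\sqrt2\sum_i\|u_i-z\| .
\end{equation}
In particular, $g$ is a truthful rule for one voter.

\begin{corollary}\label{cor:approx}
For every truthful $f$ there are regular truthful rules $f^N$ such that $f^N\to f$ in $L^2$ and the diagonals satisfy $g^N(z)\to g(z)$ for a.e.\ $z$.
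\end{corollary}

\begin{proof}
Extend each $R\in O(\V)$ to $\R^m$ by $R\ones=\ones$. Let $\psi_N$ be the probability density on $O(\V)$ proportional to $(\dim\V+\tr R|_\V)^N$. It concentrates at the identity as $N\to\infty$. So $F^N=\int(Rf)\,\psi_N(R)\,dR$ converges to $f$ in $L^2$. Its coordinates are at least $-\eta_N$, where $\eta_N=\int\|R-I\|\psi_N(R)\,dR\to0$.

Apply this average to each term of~\eqref{eq:main}. The one-voter terms become continuous, as convolutions on a compact group with a continuous kernel. By Fact~\ref{fact:harm}, only finitely many components of each $\mu_S$ survive. Thus $F^N$ agrees a.e.\ with a function of the regular form, which we use from now on. Each $Rf$ satisfies the truthfulness inequalities, so $F^N$ satisfies them a.e., and then everywhere by continuity. Hence $f^N=(F^N+\eta_N\ones)/(1+m\eta_N)$ is a regular truthful rule, and $f^N\to f$.

Let $H(z)=z\cdot g(z)$. Apply~\eqref{eq:diag} to $R^{-1}u$ and $R^{-1}z$, integrate over $R$, and let $u\to(z,\dots,z)$ through profiles where the integral formula for $F^N$ holds. This gives
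\[
z\cdot F^N(z,\dots,z)=\int H(R^{-1}z)\,\psi_N(R)\,dR .
\]
So the convex functions $z\cdot g^N(z)$ converge pointwise to $H$. By Fact~\ref{fact:convex}, their subgradients $g^N(z)$ converge to $g(z)$ wherever $H$ is differentiable.
\end{proof}

\section{Mixtures of Unilateral and Duple Rules}

We now ask when the terms in~\eqref{eq:main} can be regrouped into rules that are truthful on their own.

\begin{definition}[cf.~\cite{BBS98}]
A truthful rule is \emph{unilateral} if it depends on at most one report. A \emph{duple} is a rule
\[
u\mapsto p+w\bigl(\{i:u_i\cdot q>u_i\cdot p\}\bigr)\,(q-p),
\]
where $p,q\in\Delta$ and $w$ is a nondecreasing function from coalitions to $[0,1]$. A \emph{mixture} is a rule equal a.e.\ to $\int f_t\,\tau(dt)$, where $\tau$ is a probability measure and $(f_t)$ is a jointly measurable family of unilateral rules and duples.
\end{definition}

The answer depends on dimension, for the following intuitive reason. A small change in $u_i$ changes voter $i$'s vote only on directions $a$ nearly orthogonal to $u_i$. When $m=3$ the orthogonal directions are a single pair $\pm a$, so convexity constrains each vote separately. When $m\ge4$ they form a sphere of positive dimension. Convexity then constrains only integrals over that sphere, in which large weights of opposite sign can cancel.

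\subsection{Three Alternatives}

\begin{theorem}\label{thm:three}
If $m=3$, then every truthful rule is a mixture of unilateral rules and duples.
\end{theorem}

\begin{proof}
Here $\Sp$ is a circle. We use the representation~\eqref{eq:main} and the curvature operator $\Lambda$ of Fact~\ref{fact:plane}.

\paragraph{1. Each $\mu_S$ is a finite signed measure.}
Fix $i\in S$ and $z\in\Sp$, let $r=|S|-1$, and define
\[
q_z(u_i)=\E\Bigl[h_i(u_i,\xi_{-i})\prod_{j\in S\setminus\{i\}}(z\cdot\xi_j)\Bigr].
\]
Each $\Lambda h_i(\cdot,u_{-i})$ is a nonnegative measure of mass at most $3\sqrt2$, the perimeter of $\Delta$. So $\Lambda q_z$ is a signed measure of total variation at most $3\sqrt2$.

On the other hand, substitute~\eqref{eq:main} into $q_z$. Only the terms for $S$ and $S\setminus\{i\}$ survive the expectation, and the latter contributes a linear function of $u_i$. Since $\E[\sgn(a\cdot\xi_j)(z\cdot\xi_j)]=s_1\,a\cdot z$, the former contributes
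\[
s_1^r\sum_\ell\int|a\cdot u_i|\,(a\cdot z)^r\,Y_\ell(a)\,da .
\]
Here the $Y_\ell$ are the components of $\mu_S$, and the series converges in $L^2(\Sp)$. Each $(a\cdot z)^rY_\ell(a)$ is even, so $(\Lambda q_z)(P)=4s_1^r\,\mu_S\bigl((a\cdot z)^rP\bigr)$ for every polynomial $P$.

Take $P=(a\cdot z)^rQ$ and average over $z\in\Sp$. The average of $(a\cdot z)^{2r}$ is a positive constant, so $|\mu_S(Q)|\le C\max_\Sp|Q|$ with $C$ independent of the polynomial $Q$. By the Riesz representation theorem, $\mu_S$ is a finite signed measure.

\paragraph{2. The votes can be made monotone.}
Choose a finite even measure $\omega\ge0$ on $\Sp$ with respect to which each $\mu_S$ has a density $\rho_S$ and each $\Lambda G_i$ has a density $\gamma_i$. We may take $\rho_S(-a)=(-1)^{|S|+1}\rho_S(a)$. For $\sigma\in\{\pm1\}^n$, set
\[
P_a(\sigma)=\sum_{|S|\ge2}\rho_S(a)\prod_{j\in S}\sigma_j,\qquad
\kappa_i(a)=\max_\sigma\bigl(-\partial_iP_a(\sigma)\bigr),
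\]
where $\partial_iP_a$ is the coefficient of $\sigma_i$ in $P_a$. We have $\partial_iP_{-a}(\sigma)=\partial_iP_a(-\sigma)$, so $\kappa_i$ is even.

Let $\sigma_j(a,u)$ be $+1$ if $a\cdot u_j>0$ and $-1$ otherwise. For a.e.\ $u$, ties $a\cdot u_j=0$ occur only on an $\omega$-null set of $a$. By~\eqref{eq:main}, for a.e.\ $u_{-i}$ the function $h_i(\cdot,u_{-i})$ is a linear function plus
\[
G_i(u_i)+\int|a\cdot u_i|\,\partial_iP_a(\sigma(a,u))\,\omega(da).
\]
Its convexity means that $\gamma_i(a)+4\,\partial_iP_a(\sigma(a,u))\ge0$ for $\omega$-a.e.\ $a$. By Fubini's theorem, for $\omega$-a.e.\ $a$ this holds for a.e.\ $u_{-i}$, and hence for every pattern of the other voters' signs. Thus $\gamma_i\ge4\kappa_i$, and
\[
G_i'(z)=G_i(z)-\int|a\cdot z|\,\kappa_i(a)\,\omega(da)
\]
is convex. Also, $W_a(\sigma)=P_a(\sigma)+\sum_i\kappa_i(a)\sigma_i$ is nondecreasing in each sign. For a.e.\ $u$ we now have
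\begin{equation}\label{eq:pieces}
f(u)=p_0+\sum_i\nabla G_i'(u_i)+\int a\,W_a(\sigma(a,u))\,\omega(da).
\end{equation}

\paragraph{3. The pieces can be rescaled to rules.}
Write~\eqref{eq:pieces} as $f=p_0+\int\phi_t\,dt$. Here $t$ ranges over the voters, with counting measure, and over $\Sp$, with measure $\omega$. For a voter $t$ we let $\phi_t$ be a Borel selection of subgradients of $G_t'$.

Let $\beta_t\in\R^m$ be the coordinatewise infimum of $\phi_t$. Then $\phi_t-\beta_t$ is nonnegative, and its coordinates have a constant sum $\lambda_t\ge0$. So it is $\lambda_t$ times a unilateral rule or a duple. We have $f=c+\int(\phi_t-\beta_t)\,dt$ for a constant vector $c$, and it remains to show that $c\ge0$.

Fix an alternative $j$. Take profiles satisfying~\eqref{eq:pieces} along which every report tends to $-z^j$, the type that only wants to avoid $j$. For each $t$, the $j$th coordinate of $\phi_t$ tends to its infimum. For a voter, this follows from continuity of $G_t'$. For a direction with $a_j\ne0$, all votes eventually equal $-\sgn(a_j)$, and if $a_j=0$ the coordinate is identically zero. By dominated convergence, $c_j=\lim f_j\ge0$.

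Thus $c$ is a nonnegative multiple of a constant rule. Summing coordinates shows that the multipliers have total mass one.
\end{proof}

\subsection{Four or More Alternatives}

\begin{theorem}\label{thm:four}
For all $m\ge4$ and $n\ge2$, there is a truthful rule which is neither a mixture of unilateral rules and duples nor an a.e.\ limit of such mixtures. For $m=4$ and $n=2$ it is continuous and anonymous.
\end{theorem}

\begin{proof}
Let $S=\{1,2\}$. We first bound $\mu_S$ for mixtures, and then exceed the bound.

\paragraph{1. Mixtures have bounded weight.}
A unilateral rule has $\mu_S=0$. For a duple with $p\ne q$, let $a_0=(q-p)/\|q-p\|$, and expand $w$ in products of signs. The coefficient $\alpha$ of $\sigma_1\sigma_2$ satisfies $|\alpha|\le1$, and $\mu_S=\alpha\|q-p\|(\delta_{a_0}-\delta_{-a_0})/2$. In both cases,
\begin{equation}\label{eq:tv}
|\mu_S(Q)|\le\sqrt2\,\max_\Sp|Q|\qquad\text{for all polynomials $Q$.}
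\end{equation}
By~\eqref{eq:match}, $\mu_S(Q)$ is given by a fixed finite linear combination of Hermite coefficients of the rule. So~\eqref{eq:tv} also holds for mixtures and their a.e.\ limits.

\paragraph{2. An oscillating density.}
Let $\V_0\subseteq\V$ be the three-dimensional space of vectors supported on the first four alternatives, and let $\Sp_0$ be its unit sphere. Fix $b\in\Sp_0$, and define the odd density
\[
\rho_N(a)=\sqrt N\,(a\cdot b)\cos(N\,a\cdot b)
\]
with respect to area on $\Sp_0$. Its total variation is $2\pi\sqrt N\int_{-1}^1|x\cos Nx|\,dx$, which tends to infinity.

Its integrals along arcs, however, stay bounded. Let $a(t)$, $|t|\le\pi/2$, be a half great circle at unit speed, and let $\chi$ have bounded variation. We claim that
\begin{equation}\label{eq:osc}
\Bigl|\int\chi(t)\,\rho_N(a(t))\,dt\Bigr|\le C\bigl(\sup|\chi|+\operatorname{Var}\chi\bigr)
\end{equation}
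for an absolute constant $C$. Write $a(t)\cdot b=r\cos(t-t_0)$ with $0\le r\le1$. The set where $|\sin(t-t_0)|<N^{-1/2}$ has length $O(N^{-1/2})$, and $|\rho_N|\le\sqrt N$, so it contributes $O(\sup|\chi|)$. The rest consists of at most two intervals, on which
\[
\rho_N(a(t))=-\frac{\cot(t-t_0)}{\sqrt N}\,\frac{d}{dt}\sin\bigl(Nr\cos(t-t_0)\bigr).
\]
The first factor is monotone and at most $1$ in absolute value on each interval. Integration by parts gives~\eqref{eq:osc}.

\paragraph{3. The rule.}
Let $\hat u_i$ be the projection of $u_i$ to $\V_0$, scaled to unit length unless it is zero. Let
\[
J(x,y)=\int_{\Sp_0}a\sgn(a\cdot x)\sgn(a\cdot y)\,\rho_N(a)\,da,\qquad
f(u)=\frac{\ones_{\{1,2,3,4\}}}{4}+\frac{\hat u_1+\hat u_2}{12}+\epsilon J(\hat u_1,\hat u_2).
\]
We will choose $\epsilon>0$ independently of $N$.

Given a pole $z\in\Sp_0$, write $a=(\cos t)\,v+(\sin t)\,z$ with $v$ on the equator, so that $da=\cos t\,dt\,dv$. Along a meridian each sign factor has variation at most $4$. Applying~\eqref{eq:osc} to each coordinate shows that $\|J\|\le C_1$ for an absolute constant $C_1$. So $f$ takes values in $\Delta$ if $\epsilon C_1\le1/12$.

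For truthfulness it suffices, by symmetry, to consider voter 1. If $\hat u_1=0$, she is indifferent among all values of $f$. Otherwise let $x=\hat u_1$ and $y=\hat u_2$, and let $x'$ be a unit vector at angle $\alpha\in(0,\pi]$ from $x$. Then
\[
x\cdot\bigl(J(x,y)-J(x',y)\bigr)=2\int_L|a\cdot x|\sgn(a\cdot y)\,\rho_N(a)\,da,
\]
where $L$ is the set on which $a\cdot x$ and $a\cdot x'$ have opposite signs. Take the pole orthogonal to $x$ and $x'$. Then $L$ consists of two lunes. Each is a union of meridians indexed by an angle $\tau\in(0,\alpha)$, on which $|a\cdot x|=\cos t\,\sin\tau$.

By~\eqref{eq:osc} with $\chi(t)=\cos^2t\,\sgn(a(t)\cdot y)$, the last display is at most $C_2\int_0^\alpha\sin\tau\,d\tau=C_2(1-\cos\alpha)$ in absolute value, for an absolute constant $C_2$. Meanwhile $x\cdot(x-x')=1-\cos\alpha$. So the deviation to $x'$ is unprofitable if $\epsilon C_2\le1/12$. A report with projection zero yields the average of the outcomes for $x$ and $-x$, so it is unprofitable too.

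Thus $f$ is truthful for a fixed $\epsilon>0$ and every $N$. By Lemma~\ref{lem:match} and uniqueness, its weight $\mu_S$ is the measure $\epsilon\rho_N\,da$ on $\Sp_0\subseteq\Sp$. Polynomials are dense in $C(\Sp)$, so~\eqref{eq:tv} fails for large $N$.
\end{proof}

\section{Limits of Truthful Voting}

Theorem~\ref{thm:four} shows that an impossibility result for cardinal rules cannot be proved by checking unilateral rules and duples. Theorem~\ref{thm:main} supplies a substitute.

\subsection{An Additive Upper Bound}

Every vote term is odd in the report of each voter it involves. So the part of a rule that is even in $u_i$ does not interact with the other voters. Subtracting twice this part reflects voter $i$'s menu of lotteries through a point, and only translates the other voters' menus. The result still satisfies the truthfulness inequalities, which leads to the following bound.

\begin{theorem}\label{thm:dom}
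Let $f$ be truthful with diagonal $g$. There are functions $b_1,\dots,b_n:\T\to\R^m$, each with coordinate sum $2/n$, such that for a.e.\ $z$ and a.e.\ $u$,
\[
\sum_ib_i(z)=g(z)+g(-z)\qquad\text{and}\qquad f(u)\le\sum_ib_i(u_i)\quad\text{coordinatewise.}
\]
If $f$ is anonymous, then for a.e.\ $u$,
\begin{equation}\label{eq:dom}
f(u)\le\frac1n\sum_{i=1}^n\bigl(g(u_i)+g(-u_i)\bigr).
\end{equation}
\end{theorem}

\begin{proof}
First let $f$ be regular. On the profile $(z,\dots,z)$, the term $B_S[\rho_S]$ is odd in $z$ if $|S|$ is odd, and constant in $z$ if $|S|$ is even. Hence for some constant vector $c$ with coordinate sum $2$,
\begin{equation}\label{eq:c}
g(z)+g(-z)=c+\sum_i\bigl(\phi_i(z)+\phi_i(-z)\bigr).
\end{equation}
Set $b_i(z)=c/n+\phi_i(z)+\phi_i(-z)$ and $\tilde f(u)=f(u)-\sum_ib_i(u_i)$. We must show that $\tilde f\le0$.

Each $B_S[\rho_S]$ is odd or constant in $u_i$. Therefore $\tilde f(u_i,u_{-i})+f(-u_i,u_{-i})$ does not depend on $u_i$. Fix an alternative $j$. By truthfulness, $f_j(\cdot,u_{-i})$ is minimized at $-z^j$. So $\tilde f_j(\cdot,u_{-i})$ is maximized at $z^j$. Replacing the reports by $z^j$ one at a time gives
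\[
\tilde f_j(u)\le\tilde f_j(z^j,\dots,z^j)=g_j(z^j)-\bigl(g_j(z^j)+g_j(-z^j)\bigr)\le0 .
\]

For general $f$, take the rules $f^N$ of Corollary~\ref{cor:approx}. Their one-voter terms $\phi_i^N$ are orthogonal projections of $f^N$, so they converge in $L^2$ to $\nabla G_i$. Pass to a subsequence along which $f^N$ and each $\phi_i^N$ converge a.e. By~\eqref{eq:c}, the constants $c^N$ converge too. So the $b_i^N$ converge a.e., and both conclusions pass to the limit.

If $f$ is anonymous, then the $G_i$ are all equal. Hence so are the $b_i$, which gives~\eqref{eq:dom}.
\end{proof}

\subsection{Nearly Unanimous Rules}

\emph{Random dictatorship} selects the favorite alternative of a uniformly random voter. The case $\epsilon=0$ of the next result is Hylland's theorem~\cite{H80} for anonymous rules, up to a null set.

\begin{corollary}\label{cor:rd}
Let $f$ be truthful and anonymous. Suppose that $g_j(z)\ge1-\epsilon$ whenever $j$ is the unique favorite of $z$. Then for a.e.\ $u$, the lottery $f(u)$ is within total variation distance $4\epsilon$ of random dictatorship.
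\end{corollary}

\begin{proof}
Draw $u$ from the Gaussian distribution, and fix $j$. For each voter who ranks $j$ last, raise her utility for $j$ to an independent uniform value between her second-lowest and highest utilities, and project back to $\V$. Adding the two truthfulness inequalities for each change shows that $f_j$ does not decrease. For each changed report $z$, alternative $j$ is neither first nor last, so $g_j(z)+g_j(-z)\le2\epsilon$.

The new profile has an absolutely continuous law, so~\eqref{eq:dom} applies to it almost surely. Hence $f_j(u)\le\frac1n\sum_i\beta_{ij}$ a.e., where $\beta_{ij}=2\epsilon$ if $i$ ranks $j$ last, and $\beta_{ij}=g_j(u_i)+g_j(-u_i)$ otherwise.

For each $i$, compare $(\beta_{ij})_j$ with the indicator of her favorite. The total positive excess is at most $4\epsilon$: her last alternative contributes $2\epsilon$, and $g(u_i)$ and $g(-u_i)$ contribute at most $\epsilon$ each. Averaging over voters finishes the proof.
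\end{proof}

\subsection{Welfare}

Comparing utilities across voters requires a normalization. A vector $v\in\R^m$ is \emph{unit-range} if $\min_jv_j=0$ and $\max_jv_j=1$. It is \emph{unit-sum} if $v\ge0$ and $\sum_jv_j=1$. On either domain, a mechanism $M$ maps profiles to lotteries, and truthfulness is defined as before. Its \emph{ratio} is
\[
\inf_{v_1,\dots,v_n}\ \frac{\sum_iv_i\cdot M(v_1,\dots,v_n)}{\max_j\sum_iv_{ij}} .
\]

\begin{theorem}\label{thm:welfare}
Let $n\ge m$. The best ratio of a truthful mechanism is $\Theta(m^{-2/3})$ for unit-range utilities and $\Theta((m\log m)^{-1/2})$ for unit-sum utilities, with absolute constants.
\end{theorem}

\begin{proof}
For the impossibility results we may assume that $m$ is large.

\paragraph{1. Reduction to one convex function.}
Averaging $M$ over permutations of the voters and of the alternatives preserves truthfulness and does not lower the ratio. So assume $M$ is symmetric in both. For $z\in\T$, let $\nu(z)$ be the normalized positive affine transform of $z$ with smallest entry $0$. Then $f(u)=M(\nu(u_1),\dots,\nu(u_n))$ is an anonymous truthful rule.

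Extend its diagonal $g$ to nonconstant vectors of $\R^m$ by projecting to $\V$, and let $H(z)=\sup_{z'}z\cdot g(z')$ on $\R^m$. The function $H$ is continuous, symmetric, and nondecreasing, and $H(z)=z\cdot g(z)$ for nonconstant $z$. The numbers
\[
\delta_k=H(\ones_{\{1,\dots,k+1\}})-H(\ones_{\{1,\dots,k\}}),\qquad 1\le k<m,
\]
are nonnegative and sum to at most $1$.

Exchanging two entries of $z$ exchanges the same entries of $g(z)$. By truthfulness of $g$, it follows that $z_j>z_l$ implies $g_j(z)\ge g_l(z)$. So if $z$ has distinct entries,
\begin{equation}\label{eq:rank}
g_j(z)\le1/\operatorname{rank}_z(j).
\end{equation}
We also have $H(z+\frac12\ones_{\{m\}})\ge H(z)+\frac12g_m(z)$. Let $B\subseteq\{1,\dots,m-1\}$ have size $k$, and let $z\to\ones_B+\frac12\ones_{\{m\}}$ through vectors with distinct entries. The last two inequalities give
\begin{equation}\label{eq:supporter}
\limsup g_m(z)\le\min\{1/k,\ 2\delta_k\}.
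\end{equation}

\paragraph{2. The profiles.}
Fix $1\le k\le m/4$ and $1\le r\le n$. There are $r$ \emph{supporters}, each with utility proportional to $\ones_B+\frac12\ones_{\{m\}}$ for a set $B$ as above. Every other voter has utility $\ones_{\{j\}}$ for some $j<m$. Assign the sets and singletons cyclically. Then each $j<m$ lies in at most $\lceil rk/(m-1)\rceil$ of the sets and at most $\lceil n/(m-1)\rceil$ of the singletons.

Now perturb this profile so that each voter has distinct utilities, and each non-supporter ranks $m$ in position $\lceil m/2\rceil$. Such perturbations form a nonempty open set in every neighborhood of the profile, so we can choose them to satisfy~\eqref{eq:dom}. By~\eqref{eq:rank}, every voter has $g_m(-u_i)\le2/m$, and every non-supporter has $g_m(u_i)\le2/m$.

Let $W_j$ be the total utility for $j$ in the unperturbed profile. Letting the perturbation vanish and using~\eqref{eq:supporter}, the ratio of $M$ is at most
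\begin{equation}\label{eq:ratio}
\frac4m+\frac rn\min\Bigl\{\frac1k,\,2\delta_k\Bigr\}+\frac{\max_{j<m}W_j}{W_m}.
\end{equation}

\paragraph{3. Unit-range utilities.}
Take $k=\lceil m^{1/3}\rceil$ and $r=\lceil n/k\rceil$. Then $W_m\ge n/(2k)$, and $W_j=O(n/m)$ for $j<m$. So~\eqref{eq:ratio} is $O(1/k^2+k/m)=O(m^{-2/3})$.

\paragraph{4. Unit-sum utilities.}
Since the $\delta_k$ sum to at most $1$, some $k\le m^{1/4}$ has $\delta_k=O(1/(k\log m))$. Take this $k$ and $r=\lceil nk\sqrt{(\log m)/m}\,\rceil$, which is at most $n$ for large $m$. Then
\[
W_m=\frac r{2k+1}\ge\frac n3\sqrt{\frac{\log m}m},\qquad
W_j\le\frac1k\Bigl\lceil\frac{rk}{m-1}\Bigr\rceil+\Bigl\lceil\frac n{m-1}\Bigr\rceil=O(n/m)\quad(j<m).
\]
So each term of~\eqref{eq:ratio} is $O((m\log m)^{-1/2})$.

\paragraph{5. Matching mechanisms.}
These guarantees are known~\cite{L19,B15,BDG18}, and we include short proofs. With probability $1/2$, choose a uniformly random alternative. Otherwise pick a uniformly random voter, and choose her $l$th-ranked alternative with probability $\pi_l$, breaking ties in a fixed order. This is truthful whenever $\pi$ is nonincreasing. Let $j^*$ be an optimal alternative, with average utility $W$. On both domains the uniform lottery gives average utility at least $1/m$.

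For unit-sum utilities, let $\pi_l=1/(lL)$ with $L=\sum_{l\le m}1/l$. A voter's utility for her $l$th alternative is at most $1/l$, so the second branch chooses $j^*$ with probability at least $W/L$. The ratio is at least $\frac12\bigl(\frac1{mW}+\frac WL\bigr)\ge(mL)^{-1/2}$.

For unit-range utilities, let $\pi$ be uniform on the first $k=\lceil m^{1/3}\rceil$ ranks. Suppose that at least half of $W$ comes from voters who rank $j^*$ outside their top $k$. Then the uniform lottery gives average utility at least $kW/(2m)$, and the ratio is at least $k/(4m)$. Otherwise, at least a fraction $W/2$ of the voters rank $j^*$ in their top $k$. The ratio is then at least $\frac12\bigl(\frac1{mW}+\frac W{2k}\bigr)\ge(2mk)^{-1/2}$. Both bounds are $\Omega(m^{-2/3})$.
\end{proof}

\section{Discussion}

We have determined how the single-agent convexity conditions fit together when several voters share one lottery. Intensities of preference enter through terms belonging to individual voters, and all interaction passes through yes/no comparisons of lotteries. For three alternatives this gives exactly the mixtures of Barber\`a et al.~\cite{BBS98}. For more alternatives there are other rules, but they do not improve the order of the welfare guarantee.

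Our characterization does not describe a rule on null sets of profiles. There, as in serial dictatorship, one voter's indifference can be resolved by the others. It also leaves convexity as a joint condition on the terms of~\eqref{eq:main}, and Theorem~\ref{thm:four} shows that monotonicity of each vote cannot replace that condition. This suggests the following problem.

\begin{question}
For $m\ge4$, what are the extreme points of the convex set of truthful rules, up to null sets?
\end{question}

Finally, our proof uses the full type space, since it averages over Gaussian types and reverses preferences. In random assignment and fair division, agents care only about their own shares, so neither step applies as it stands. It would be interesting to know what replaces~\eqref{eq:main} in those settings.

\appendix
\section{Analysis Primer}\label{sec:primer}

We state here the standard results used above.

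\begin{fact}[{\cite[Theorems 24.5, 25.1, 25.2, 25.5]{Roc70}}]\label{fact:convex}
A convex function $H:\V\to\R$ is differentiable a.e. It is differentiable wherever its partial derivatives exist, and there its gradient is its only subgradient. If finite convex functions $H_N$ converge pointwise to $H$, and $H$ is differentiable at $z$, then any subgradients of $H_N$ at $z$ converge to $\nabla H(z)$.
\end{fact}

\begin{fact}[{see \cite[Chapter 11]{OD14}}]\label{fact:hermite}
The products $\mathrm{He}_\alpha$ of Hermite polynomials in orthonormal coordinates form an orthogonal basis of Gaussian $L^2$. For $\phi\in L^2$, the function $x\mapsto\E\,\phi(x+\xi)$ is smooth, and its derivative $\partial^\alpha$ at $0$ equals $\E[\phi(\xi)\,\mathrm{He}_\alpha(\xi)]$.
\end{fact}

\begin{fact}[{see \cite[Chapter 3]{Gro96} and \cite[Chapter 5]{Fol95}}]\label{fact:harm}
The polynomial functions on $\Sp$ are the orthogonal direct sum of the spaces $\Hh_\ell$, and members of $\Hh_\ell$ have parity $(-1)^\ell$. The $\Hh_\ell$ are pairwise inequivalent, absolutely irreducible representations of $O(\V)$. Let $\chi_\ell$ be their characters and $dR$ the Haar probability measure. In any strongly continuous orthogonal representation of $O(\V)$, the operators
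\[
\Pi_\ell=\dim\Hh_\ell\int\chi_\ell(R)\,R\,dR
\]
are mutually orthogonal projections. On polynomial functions, $\Pi_\ell$ projects onto $\Hh_\ell$. If $\psi$ is a polynomial in the entries of $R$, then $\int\psi(R)\,R\,dR$ vanishes on $\Hh_\ell$ for all but finitely many $\ell$.
\end{fact}

The last statement follows from Schur orthogonality, because the translates of $\psi$ span a finite-dimensional space.

\begin{fact}[see \cite{Sch14}]\label{fact:plane}
Let $\dim\V=2$, and let $h$ be continuous and positively homogeneous. View $h$ on $\Sp$ as a function of the angle, and let $\Lambda h$ be the distribution $h+h''$ rotated by a right angle. Then $\Lambda$ annihilates linear functions, and $h$ is convex if and only if $\Lambda h$ is a nonnegative measure. In that case its mass is the perimeter of the convex set with support function $h$. For a finite even signed measure $\mu$, the function $h(z)=\int|a\cdot z|\,\mu(da)$ has $\Lambda h=4\mu$.
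\end{fact}

The last statement follows by integrating the identity $\Lambda h=2(\delta_a+\delta_{-a})$ for $h(z)=|a\cdot z|$.

\begin{thebibliography}{99}

\bibitem{ACKKS26} G.~Anastasiadis, G.~Christodoulou, E.~Koutsoupias, A.~Kov\'acs, and C.~Schecker. Tight bounds for fractional and randomized truthful scheduling. arXiv:2611.06642, 2026.

\bibitem{BBS98} S.~Barber\`a, A.~Bogomolnaia, and H.~van der Stel. Strategy-proof probabilistic rules for expected utility maximizers. \emph{Mathematical Social Sciences} 35, 1998.

\bibitem{BDG18} U.~Bhaskar, V.~Dani, and A.~Ghosh. Truthful and near-optimal mechanisms for welfare maximization in multi-winner elections. \emph{AAAI}, 2018.

\bibitem{BG18} U.~Bhaskar and A.~Ghosh. On the welfare of cardinal voting mechanisms. \emph{FSTTCS}, 2018.

\bibitem{B15} C.~Boutilier, I.~Caragiannis, S.~Haber, T.~Lu, A.~D. Procaccia, and O.~Sheffet. Optimal social choice functions: A utilitarian view. \emph{Artificial Intelligence} 227, 2015.

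\bibitem{DPS07} B.~Dutta, H.~Peters, and A.~Sen. Strategy-proof cardinal decision schemes. \emph{Social Choice and Welfare} 28, 2007.

\bibitem{FT10} U.~Feige and M.~Tennenholtz. Responsive lotteries. \emph{SAGT}, 2010.

\bibitem{FM14} A.~Filos-Ratsikas and P.~B. Miltersen. Truthful approximations to range voting. \emph{WINE}, 2014.

\bibitem{Fol95} G.~B. Folland. \emph{A Course in Abstract Harmonic Analysis}. CRC Press, 1995.

\bibitem{FK} R.~M. Frongillo and I.~A. Kash. General truthfulness characterizations via convex analysis. arXiv:1211.3043.

\bibitem{G73} A.~Gibbard. Manipulation of voting schemes: A general result. \emph{Econometrica} 41, 1973.

\bibitem{G77} A.~Gibbard. Manipulation of schemes that mix voting with chance. \emph{Econometrica} 45, 1977.

\bibitem{G78} A.~Gibbard. Straightforwardness of game forms with lotteries as outcomes. \emph{Econometrica} 46, 1978.

\bibitem{Gro96} H.~Groemer. \emph{Geometric Applications of Fourier Series and Spherical Harmonics}. Cambridge University Press, 1996.

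\bibitem{H80} A.~Hylland. Strategy proofness of voting procedures with lotteries as outcomes and infinite sets of strategies. Manuscript, 1980.

\bibitem{K02} G.~Kalai. A Fourier-theoretic perspective on the Condorcet paradox and Arrow's theorem. \emph{Advances in Applied Mathematics} 29, 2002.

\bibitem{L19} S.~Lee. Maximization of relative social welfare on truthful cardinal voting schemes. arXiv preprint, 2019.

\bibitem{Li26} Y.~Li. Sharp bounds for truthful-in-expectation scheduling. arXiv:2611.05134, 2026.

\bibitem{N13} S.~Nandeibam. The structure of decision schemes with cardinal preferences. \emph{Review of Economic Design} 17, 2013.

\bibitem{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{R79} K.~Roberts. The characterization of implementable choice rules. In J.-J. Laffont, editor, \emph{Aggregation and Revelation of Preferences}. North-Holland, 1979.

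\bibitem{Roc70} R.~T. Rockafellar. \emph{Convex Analysis}. Princeton University Press, 1970.

\bibitem{S75} M.~A. Satterthwaite. Strategy-proofness and Arrow's conditions. \emph{Journal of Economic Theory} 10, 1975.

\bibitem{Sch14} R.~Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition. Cambridge University Press, 2014.

\bibitem{WXZ26} W.~Wang, C.~Xu, and Y.~Zhang. Tight analysis of randomized truthful scheduling: An $(m+1)/2$ lower bound. arXiv:2611.05142, 2026.

\bibitem{W76} W.~Weil. Centrally symmetric convex bodies and distributions. \emph{Israel Journal of Mathematics} 24, 1976.

\end{thebibliography}

\end{document}
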